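\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Elliptic islands in the real character varieties of surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the action of the mapping class group on the real character variety of a surface with boundary does not, in general, split into a properly discontinuous part and an ergodic part. We construct invariant open sets of representations which send every essential two-sided simple closed curve to a hyperbolic element, and on which the action is recurrent but not ergodic. Such sets exist for the four-holed sphere, for the three-holed projective plane, and for every compact surface with $\chi\le-2$ and at least two boundary components, except possibly the two-holed torus.
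\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact connected surface with non-empty boundary, and let $G$ be $\SL(2,\R)$, $\PSL(2,\R)$ or $\PGL(2,\R)$. The pure mapping class group $\MCG(\Sigma)$ acts on the character variety $\X(\Sigma,G)$. It preserves each \emph{relative} character variety, obtained by fixing the traces of the boundary curves. In this article we show that this action can have the mixed behaviour of a non-integrable area-preserving map.

The model for what one expects is Goldman's theorem on the one-holed torus \cite{Gol}. Up to measure zero, each of its real relative character varieties with boundary trace different from $2$ consists of a domain of discontinuity and at most one ergodic piece. On the ergodic piece some simple closed curve is elliptic. Goldman, McShane, Stantchev and Tan \cite{GMST} studied the non-orientable surfaces with the same fundamental group. For closed surfaces a similar dichotomy is conjectured; see March\'e--Wolff \cite{MW}, the recent progress of Lin \cite{Lin} and Wan \cite{Wan}, and the survey \cite{CMS}.

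The next case is that of the free group of rank three. Following Bowditch \cite{Bow} and Tan--Wong--Zhang \cite{TWZ}, Maloni--Palesi--Tan \cite{MPT} and Maloni--Palesi \cite{MP} found domains of discontinuity for the four-holed sphere $S$ and for the three-holed projective plane $N$. These \emph{Bowditch sets} are defined by two conditions on the essential two-sided simple closed curves:
\begin{enumerate}[{(BQ1)}]
\item none of them has trace in $[-2,2]$;
\item for every $K$, only finitely many of them have trace of modulus at most $K$.
\end{enumerate}
In \cite[Section 5.2]{MP}, Maloni and Palesi ask for a decomposition of the real characters of such surfaces like the one in Goldman's theorem. We prove that there is no decomposition of that form, because of a third kind of behaviour.

Below, a simple closed curve is \emph{essential} if it is not peripheral and bounds neither a disc nor a M\"obius strip. Its \emph{length} for $\rho$ is the translation length of its image on $\mathbb H^2$. A character $\rho$ is \emph{recurrent} if $g_j\rho\to\rho$ for a sequence of distinct mapping classes $g_j$. Measures are in the Lebesgue class.

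\begin{Definition}
An \emph{island} is a non-empty open $\MCG(\Sigma)$-invariant set $\U\subset\X(\Sigma,G)$ with the following properties.
\begin{enumerate}[{(I1)}]
\item For each $\rho\in\U$, the lengths of the essential two-sided simple closed curves are bounded away from zero. In particular all these curves are hyperbolic.
\item For each $\rho\in\U$, infinitely many of these curves have length less than $3$. Almost every $\rho\in\U$ is recurrent.
\item Every non-empty intersection of $\U$ with a relative character variety contains infinitely many disjoint, non-empty, invariant, relatively open sets.
\end{enumerate}
\end{Definition}

Thus (BQ1) holds on an island and (BQ2) fails. An island meets no domain of discontinuity, and the action on a relative character variety that meets it is not ergodic on the complement of any domain of discontinuity. The main results of this paper are the following.

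\begin{introthm}\label{A}
The $\SL(2,\R)$ character varieties of the four-holed sphere and of the three-holed projective plane contain islands.
\end{introthm}

\begin{introthm}\label{B}
Let $\Sigma$ be a compact connected surface with $\chi(\Sigma)\le-2$ and at least two boundary components, other than the two-holed torus. Let $G=\PSL(2,\R)$ if $\Sigma$ is orientable, and $G=\PGL(2,\R)$ otherwise. Then $\X(\Sigma,G)$ contains an island.
\end{introthm}

Two earlier lines of work are close to these results. Yang \cite{Yang} found non-Fuchsian representations of the four-punctured sphere for which every essential simple closed curve is hyperbolic; see Joshi--Ryu \cite{JR} for recent work on punctured surfaces. Yang's examples have parabolic boundary, so they form a null set in the full character variety, and the action on their components is ergodic. Islands are open in the full character variety. Secondly, Brown \cite{Br} and Forni--Goldman--Lawton--Matheus \cite{FGLM} applied KAM theory to a \emph{single} pseudo-Anosov class acting on unitary characters. In that setting the whole mapping class group is ergodic, so other mapping classes destroy the invariant curves. What is new here is an elliptic fixed point whose invariant curves survive the whole group.

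\smallskip
The strategy is as follows. A character of $S$ labels the complementary regions of a trivalent tree by traces, and a pseudo-Anosov class $\phi$ translates along an axis in this tree. We find an explicit fixed point $P$ of $\phi$ at which the traces grow along every branch leaving the axis. Near $P$, the dynamics of the whole group therefore reduces to that of $\phi$. After rescaling, $\phi$ is close to an area-preserving H\'enon map, and Moser's twist theorem shows that $P$ is stable. Other surfaces are obtained by attaching Fuchsian pieces to two boundary components of $S$. Escaping branches are Bowditch's idea \cite{Bow}, and rescaling to the H\'enon family near a tangency is a classical technique \cite{PT}.

Section \ref{s:not} fixes the notation. In Section \ref{s:analysis} we construct $P$ and control all the traces near it. In Section \ref{s:henon} we prove that $P$ is stable and treat the four-holed sphere. The proofs are completed in Section \ref{s:proofs}, and Section \ref{s:remarks} lists the cases left open. Appendix \ref{app} contains the computation of a Birkhoff invariant.

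\section{Notations}\label{s:not}

\subsection{The four-holed sphere $S$}

We refer to \cite{MPT} for the facts in this subsection and the next. Write $\pi_1(S)=\langle\alpha,\beta,\gamma,\delta\mid\alpha\beta\gamma\delta\rangle$. Let $a,b,c,d$ be the traces of the four generators, and let $x,y,z$ be the traces of $\alpha\beta$, $\beta\gamma$, $\alpha\gamma$. Characters are the solutions of
\begin{equation}\label{vertex}
F:=x^2+y^2+z^2+xyz-px-qy-rz-s=0,
\end{equation}
where
\[
p=ab+cd,\quad q=bc+ad,\quad r=ac+bd,\quad s=4-a^2-b^2-c^2-d^2-abcd .
\]
Let $\X\subset\R^7$ be the set of real solutions. An irreducible real character with some trace outside $[-2,2]$ comes from a representation into $\SL(2,\R)$, unique up to conjugation in $\mathrm{GL}(2,\R)$ \cite[Proposition III.1.1]{MS}. All the characters that we use are of this kind.

The involutions
\[
\theta_x\colon x\mapsto p-yz-x,\qquad \theta_y\colon y\mapsto q-xz-y,\qquad \theta_z\colon z\mapsto r-xy-z
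\]
each fix the other six coordinates. The group $\MCG(S)$ acts as the group of words of even length in them. It preserves the area form $dx\wedge dz/\partial_yF$ on each relative character variety.

\subsection{The tree and Markoff maps}

Let $T$ be the planar trivalent tree dual to the Farey triangulation. Its complementary regions are the essential simple closed curves of $S$. A character defines a \emph{Markoff map} $\psi$, which assigns to each region its trace. The regions have three colours $x,y,z$, according to how they partition the boundary components. The three values around a vertex solve \eqref{vertex}, and crossing an edge applies one of the three involutions.

Let $\omega$ be a region and $e\in\{b,d\}$. We denote by $k_e(\omega)$ the trace of the other boundary component on the same side of $\omega$ as the one with trace $e$. For the colours $x,y,z$ respectively,
\[
k_d=c,\ a,\ b\qquad\text{and}\qquad k_b=a,\ c,\ d .
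\]
We also set
\begin{equation}\label{Q}
Q_e(\omega)=\psi(\omega)^2-e\,k_e(\omega)\,\psi(\omega)+k_e(\omega)^2 .
\end{equation}
The sign of this quantity will decide whether we can attach other surfaces to $S$.

\subsection{The mapping class $\phi$}

Let
\[
\sigma=\theta_y\theta_x\theta_y,\qquad \phi=\theta_z\sigma\in\MCG(S).
\]
The \emph{axis} of $\phi$ is the line in $T$ whose edges are labelled periodically by $\theta_y,\theta_x,\theta_y,\theta_z$. For a character $\rho$, the triples at its vertices are
\begin{equation}\label{axis}
\phi^n\rho,\qquad \theta_y\phi^n\rho,\qquad \theta_x\theta_y\phi^n\rho,\qquad \sigma\phi^n\rho\qquad(n\in\Z).
\end{equation}
The edge that leaves the axis is labelled $\theta_x$ at the first and fourth of these vertices, and $\theta_z$ at the second and third.

\subsection{The twist theorem}

A fixed point of an area-preserving local diffeomorphism of a surface is a \emph{twist point} if its eigenvalues are $e^{\pm i\vartheta}$ with $\vartheta$ real and $e^{ik\vartheta}\ne1$ for $1\le k\le4$, and its first Birkhoff invariant is not zero. Among area-preserving maps this is an open condition on the $3$-jet. We use Moser's theorem in the following form \cite[\S\S32--34]{SM}.

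\begin{Theorem}[Moser]\label{moser}
Let $f$ act fibrewise on a smooth family of surfaces, preserving a smooth family of area forms. Let $P$ be a twist point of $f$ in its fibre. Then every neighbourhood $\W$ of $P$ in the total space contains a neighbourhood $\W_0$ of $P$ such that $f^n(\W_0)\subset\W$ for all $n\in\Z$.
\end{Theorem}

Indeed, $P$ is surrounded by arbitrarily small invariant closed curves, and such curves persist in the nearby fibres.

\section{Analysis of a family of Markoff maps}\label{s:analysis}

\subsection{A family of fixed points}

For small $\e>0$ put
\[
\mu=1-\e^2,\qquad \kappa=\frac{\mu(1+4\mu)}{4-\frac{20}{3}\e^2},\qquad t=\frac{\mu(1-2\kappa)}{\e\kappa}.
\]
Take the boundary traces
\[
a=\frac{1+\e^2-\kappa/2}{\e},\qquad b=\kappa+\frac{\mu}{\kappa},\qquad c=\frac{1-4\mu}{2\e},\qquad d=-2,
\]
and set
\[
x_0=t-c,\qquad y_0=\kappa t-a,\qquad \bar y_0=\frac t2-a,\qquad z_0=\e t-b .
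\]
Let $P=(x_0,y_0,z_0)$ and $\bar P=(x_0,\bar y_0,z_0)$, with these boundary traces.

\begin{Lemma}\label{fixed}
The points $P$ and $\bar P$ lie in $\X$, and $\theta_yP=\bar P$, $\theta_x\bar P=\bar P$, $\theta_zP=P$. In particular $\phi P=P$.
\end{Lemma}

\begin{proof}
When $d=-2$, the substitution $u=x+c$, $v=y+a$, $w=z+b$ turns \eqref{vertex} into
\[
u^2+v^2+w^2+uvw=c\,vw+a\,uw+b\,uv .
\]
Take $u=t$ and $w=\e t$. As an equation in $v$, its roots have product and sum
\[
t^2(1+\e^2-a\e)=\tfrac12\kappa t^2,\qquad t(c\e+b-\e t)=(\kappa+\tfrac12)t .
\]
So the roots are $\kappa t$ and $t/2$. This shows that $P,\bar P\in\X$ and $\theta_yP=\bar P$.

At $\bar P$, the roots in $u$ have product $v^2+w^2-cvw=t^2(\frac14+\e^2-\frac12c\e)=t^2$, so $t$ is a double root. At $P$, the roots in $w$ have product $u^2+v^2-buv=t^2(1+\kappa^2-b\kappa)=\e^2t^2$, so $\e t$ is a double root.
\end{proof}

The lemma can be restated as
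\begin{equation}\label{pqr}
p=2x_0+\bar y_0z_0,\qquad q=y_0+\bar y_0+x_0z_0,\qquad r=2z_0+x_0y_0 .
\end{equation}
Direct substitution gives
\begin{equation}\label{exact}
x_0=\frac{a-2\e}{\kappa},\qquad y_0=\kappa c-2\e,\qquad z_0=-2\mu-\kappa,
\end{equation}
and
\begin{equation}\label{tangent}
\bar y_0-x_0z_0=\frac1\e\Bigl(\frac{\mu(1+4\mu)}{2\kappa}-2\Bigr)=-\frac{10}{3}\,\e .
\end{equation}
The value of $\kappa$ was chosen to obtain \eqref{tangent}.

We also need the first values off the axis. Write
\[
\theta_z\bar P=(x_0,\bar y_0,z_1),\qquad \theta_xP=(x_1,y_0,z_0),
\]
\[
\theta_z\theta_xP=(x_1,y_0,z_2),\qquad \theta_y\theta_xP=(x_1,y_1,z_0).
\]
By \eqref{pqr},
\begin{align*}
z_1&=z_0+x_0(y_0-\bar y_0), & x_1&=x_0+z_0(\bar y_0-y_0),\\
z_2&=z_0+y_0(x_0-x_1), & y_1&=\bar y_0+z_0(x_0-x_1).
\end{align*}
As $\e\to0$ we have the following limits, in which all decimals are exact:
\begin{equation}\label{limits}
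\begin{aligned}
\kappa&\to1.25, & b&\to2.05, & z_0&\to-3.25,\\
\e t&\to-1.2, & \e a&\to0.375, & \e c&\to-1.5,\\
\e x_0&\to0.3, & \e y_0&\to-1.875, & \e\bar y_0&\to-0.975,\\
\e p&\to3.76875,\quad & \e q&\to-3.825,\quad & \e^2r&\to-0.5625,\\
\e x_1&\to-2.625, & \e y_1&\to-10.48125,\quad & \e^2z_1&\to-0.27,\\
 & & & & \e^2z_2&\to-5.484375 .
\end{aligned}
\end{equation}

\subsection{Escaping edges}

Consider a directed edge of $T$. Let $A,B$ be the values of the two regions containing it, and let $C$ be the value of the third region at its head. Let $p_A,p_B,p_C$ be the constants among $p,q,r$ that correspond to their colours. We call the edge \emph{escaping} if $3<|A|<|C|$, $3<|B|<|C|$, and
\begin{equation}\label{esc}
|p_A|<\frac{|BC|}{6},\qquad |p_B|<\frac{|AC|}{6},\qquad |p_C|<\frac{\min(|A|,|B|)^2\,|C|}{12}.
\end{equation}

\begin{Lemma}\label{escape}
The two edges that follow an escaping edge are escaping. Every region beyond the head of an escaping edge, other than the three regions at that vertex, has $|\psi|>\frac32|C|$.
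\end{Lemma}

\begin{proof}
By symmetry, consider the edge that replaces $A$ by $A'=p_A-BC-A$. Since $|A|<|C|<|BC|/3$,
\[
|A'|>\bigl(1-\tfrac16-\tfrac13\bigr)|BC|=\tfrac12|BC|>\tfrac32|C| .
\]
So $3<|B|<|C|<|A'|$. Moreover,
\[
|p_B|<\frac{|AC|}6<\frac{|A'C|}6,\qquad
|p_C|<\frac{|B|^2|C|}{12}<\frac{|BA'|}6,\qquad
|p_A|<\frac{|A'|}3<\frac{|B|^2|A'|}{12}.
\]
These are the conditions \eqref{esc} for the new edge. The second statement follows by induction.
\end{proof}

\subsection{Trapped characters}

We can now control every simple closed curve, as long as the $\phi$-orbit stays near $P$.

\begin{Proposition}\label{trapped}
For every sufficiently small $\e$ there is a bounded neighbourhood $\W$ of $P$ in $\X$, on which $2.04<b<2.1$ and $|d|<2.1$, with the following property. If $\phi^n\rho\in\W$ for all $n\in\Z$, then the Markoff map $\psi$ of $\rho$ satisfies:
\begin{enumerate}[(i)]
\item $|\psi(\omega)|>3$ for every region $\omega$;
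\item infinitely many regions have $|\psi(\omega)|<4$, and their values are exactly the numbers $z(\phi^n\rho)$;
\item $|\psi(\omega)+k_d(\omega)|>1$ for every region $\omega$;
\item $Q_b(\omega)>\frac14$ and $Q_d(\omega)>\frac14$ for every region $\omega$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first check finitely many strict inequalities at $P$.

\smallskip
\emph{Step 1: three escaping edges.} For small $\e$, the edges leading to
\[
(x_0,\bar y_0,z_1),\qquad (x_1,y_0,z_2),\qquad (x_1,y_1,z_0),
\]
with new values $z_1$, $z_2$ and $y_1$, are escaping. For the first two, $A$ and $B$ have order $\e^{-1}$ and $C$ has order $\e^{-2}$. The left sides of \eqref{esc} have orders $\e^{-1},\e^{-1},\e^{-2}$, and the right sides have orders $\e^{-3},\e^{-3},\e^{-4}$.

For the third, $(A,B,C)=(x_1,z_0,y_1)$. By \eqref{limits}, the conditions \eqref{esc} follow from
\[
3.77<\frac{3.25\cdot10.48}{6},\qquad 0.57<\frac{2.625\cdot10.48}{6},\qquad 3.83<\frac{3.25^2\cdot10.48}{12}.
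\]
In all three cases $\frac32|C|>15/\e$. Also $|z_1|,|z_2|>15/\e$, and all boundary traces have modulus less than $2/\e$.

\smallskip
\emph{Step 2: the six remaining values.} These are $x_0,x_1,y_0,\bar y_0,y_1,z_0$. We have $3<|z_0|<4$, and the other five tend to infinity as $\e\to0$.

By \eqref{limits}, $\psi+k_d$ tends to $-1.2$ for $z_0$ and has order exactly $\e^{-1}$ for the other five. Since $d=-2$, we have $Q_d=(\psi+k_d)^2>1$ for all six.

For $Q_b$, write $k=k_b$ and use $b=\kappa+1/\kappa-\e^2/\kappa$:
\[
Q_b=(\psi-\kappa k)(\psi-k/\kappa)+\e^2k\psi/\kappa .
\]
For $x_1$, $\bar y_0$ and $y_1$, the limit of $\e\psi$ lies outside the closed interval between the limits of $\e\kappa k$ and $\e k/\kappa$. This interval is $[0.3,\,0.46875]$ for $x_1$, and $[-1.875,\,-1.2]$ for the other two. So $Q_b\to+\infty$ in these cases. For $z_0$ we get $Q_b\to(-0.75)(-1.65)>1$. For $x_0$ and $y_0$ the leading term cancels, and \eqref{exact} gives
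\begin{align*}
Q_b(x_0)&=-\frac{2\e}{\kappa}(x_0-\kappa a)+\frac{\e^2ax_0}{\kappa}\longrightarrow0.27+0.09=0.36,\\
Q_b(y_0)&=-2\e\Bigl(y_0-\frac c\kappa\Bigr)+\frac{\e^2cy_0}{\kappa}\longrightarrow1.35+2.25=3.6 .
\end{align*}

\smallskip
\emph{Step 3: conclusion.} Fix $\e$ small enough for Steps 1 and 2. At $\rho=P$, the four triples in \eqref{axis} are $P,\bar P,\bar P,P$. Choose $\W$ so small that, for every $\rho\in\W$, all the strict inequalities above still hold at the four vertices with $n=0$ and at the corresponding vertices off the axis. This is a finite number of open conditions.

Suppose that $\phi^n\rho\in\W$ for all $n$. Then the inequalities hold along the whole axis, and every ray leaving the axis passes through an escaping edge after one or two steps. By Lemma \ref{escape}, each region is either of one of the six types in Step 2, or has $|\psi|>15/\e$. In the second case $|k_e|<2/\e$ and $|e|<2.1$, so (i), (iii) and (iv) are clear.

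The only regions with $|\psi|<4$ are the regions of colour $z$ along the axis. There is one for each period, and its value is $z(\phi^n\rho)$ because $\sigma$ preserves $z$. This proves (ii).
\end{proof}

The trace of the commutator of the generators of the pair of pants with boundary traces $b,d,z$ is $b^2+d^2+z^2-bdz-2$. At $P$ it equals $2+(z_0+b)^2\neq2$. We may therefore assume that all characters in $\W$ are irreducible.

\section{The H\'enon limit and the four-holed sphere}\label{s:henon}

\subsection{Rescaling}

At $P$ we have $\partial_yF=y_0-\bar y_0\ne0$. So the relative character varieties are smooth near $P$, with local coordinates $(x,z)$.

\begin{Proposition}\label{twist}
For every sufficiently small $\e$, the point $P$ is a twist point of $\phi$ in its relative character variety.
\end{Proposition}

\begin{proof}
Composing the three involutions gives
\[
\sigma(x,y,z)=(x-\xi,\ y+z\xi,\ z),\qquad\text{where}\quad \xi=2x+(q-y)z-xz^2-p .
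\]
Introduce coordinates $X,Y,Z$ by
\[
x=x_0+\e^3X,\qquad y=y_0+\e^3Y,\qquad z=z_0+\e^2Z .
\]
By \eqref{pqr} and \eqref{tangent}, we have the exact formulas
\begin{align*}
\e^{-3}\xi&=(2-z^2)X-zY-\tfrac{10}3Z-(\e x_0)Z^2,\\
Z\circ\theta_z&=-Z-(\e y_0)X-(\e x_0)Y-\e^4XY .
\end{align*}
The gradient of $F$ in $(x,y,z)$ at $P$ is $(y_0-\bar y_0)(z_0,1,0)$, by \eqref{pqr}. Expanding the cubic $F$ at $P$, we find
\[
\e^{-2}F=\e(y_0-\bar y_0)(z_0X+Y)+O(\e^2),
\]
where the error is a cubic polynomial in $X,Y,Z$ with coefficients $O(\e^2)$.

Since $\e(y_0-\bar y_0)\to-0.9$, the surface $F=0$ converges smoothly near the origin to the plane $Y=3.25\,X$. On this plane $(2-z^2)X-zY$ tends to $2X$. Hence, in the coordinates $(X,Z)$, the two involutions converge smoothly to
\[
\sigma(X,Z)=\bigl(-X+\tfrac{10}3Z+0.3\,Z^2,\ Z\bigr),\qquad
\theta_z(X,Z)=(X,\ -Z+0.9\,X).
\]
An orbit of their composition satisfies
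\[
X_{n+1}+X_n=\tfrac{10}3Z_n+0.3\,Z_n^2,\qquad Z_{n+1}+Z_n=0.9\,X_{n+1}.
\]
Eliminating $X_n$ and putting $u_n=0.27\,Z_n$, we obtain
\begin{equation}\label{henon}
u_{n+1}+u_{n-1}=u_n+u_n^2 .
\end{equation}
So the limit of $\phi$ is linearly conjugate to the area-preserving H\'enon map \eqref{henon}. By Lemma \ref{birkhoff}, the origin is a twist point of this map.

The invariant area form of $\phi$ converges, after multiplication by a constant, to $dX\wedge dZ$. The eigenvalues and the first Birkhoff invariant depend continuously on the $3$-jet, so the proposition follows.
\end{proof}

\subsection{The island of the four-holed sphere}

From now on we fix $\e$ so small that Propositions \ref{trapped} and \ref{twist} hold. We shrink $\W$ so that $\partial_yF$ is bounded away from zero on it. Let $\W_0\subset\W$ be an open neighbourhood of $P$ given by Theorem \ref{moser}.

For boundary traces $\tau$ close to those of $P$, the fixed point $P$ continues to a twist point $P_\tau$. After shrinking $\W_0$, we may assume that every relative character variety meeting $\W_0$ has its point $P_\tau$ in $\W_0$. Define
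\[
\V=\bigcup_{n\in\Z}\phi^n(\W_0)\subset\W .
\]
This is a $\phi$-invariant open neighbourhood of $P$ in $\X$, and Proposition \ref{trapped} applies to all its points.

\begin{proof}[Proof of Theorem \ref{A} for $S$]
Let $\U=\MCG(S)\cdot\V$. Property (I1) and the first part of (I2) follow from parts (i) and (ii) of Proposition \ref{trapped}, since a trace of modulus less than $4$ gives a length less than $3$.

The intersection of $\V$ with a relative character variety is $\phi$-invariant and has finite area. By Poincar\'e's recurrence theorem and Fubini's theorem, almost every point of $\V$ is recurrent. The same then holds for $\U$.

For (I3), consider the $\MCG(S)$-invariant function $f(\rho)=\inf_\omega|\psi(\omega)|$. On $\V$ we have
\[
f(\rho)=\inf_n|z(\phi^n\rho)| .
\]
Fix boundary traces $\tau$ that occur in $\U$. By Theorem \ref{moser} applied at $P_\tau$, the function $f$ is continuous at $P_\tau$, where its value is $|z(P_\tau)|$.

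Suppose that $t_{j-1}<|z(P_\tau)|$ has been chosen. Take a neighbourhood of $P_\tau$, in the relative character variety and inside $\V$, on which $f>t_{j-1}$. Since $z$ is a local coordinate, this neighbourhood contains a non-empty open set $O_j$ on which $|z|<t_j$, for some $t_j<|z(P_\tau)|$. Then $t_{j-1}<f<t_j$ on $O_j$. The invariant open sets $\MCG(S)\cdot O_j$ are therefore pairwise disjoint.
\end{proof}

\section{Other surfaces and proofs of the theorems}\label{s:proofs}

\subsection{The three-holed projective plane $N$}

We use the description in \cite[Section 2]{MP}. A character of $N$ with boundary traces $\lambda_{12}=\lambda_{34}$, $\lambda_{13}=\lambda_{24}$, $\lambda_{23}=\lambda_{14}$ is a \emph{Markoff quad} $(a_1,a_2,a_3,a_4)$, that is, a solution of
\begin{equation}\label{quad}
\sum_ia_i^2+a_1a_2a_3a_4=\sum_{i<j}\lambda_{ij}a_ia_j+4-\lambda_{12}^2-\lambda_{13}^2-\lambda_{23}^2-\lambda_{12}\lambda_{13}\lambda_{23}.
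\end{equation}
The quads obtained from it by the moves
\begin{equation}\label{move}
a_i\longmapsto a_i'=\sum_{j\ne i}\lambda_{ij}a_j-\prod_{j\ne i}a_j-a_i
\end{equation}
label the vertices of a $4$-valent tree. Their entries are the traces of the one-sided simple closed curves. The traces of the essential two-sided curves are the numbers $a_ia_j-\lambda_{ij}$ at these vertices. Products of an even number of moves belong to $\MCG(N)$.

\begin{proof}[Proof of Theorem \ref{A} for $N$]
Cutting $N$ along the fourth one-sided curve gives the four-holed sphere $S$. Put $m=a_4$ and $(a,b,c)=(\lambda_{24},\lambda_{34},\lambda_{14})$, and let
\[
d=m^2-2,\qquad x=ma_1-c,\qquad y=ma_2-a,\qquad z=ma_3-b .
\]
For $m\ne0$, equation \eqref{quad} multiplied by $m^2$ becomes \eqref{vertex}. The moves on $a_1,a_2,a_3$ become $\theta_x,\theta_y,\theta_z$.

Let $M\geq 2$ bound $|a|,|b|,|c|$ on $\W$, and put $R=\sqrt{3M+3}$. Let $\V_N$ be the set of real quads with $0<|m|<1/R$ whose associated point of $\X$ lies in $\V$. It is open, and it is non-empty because $\V$ is a neighbourhood of a point with $d=-2$.

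Take a quad in $\V_N$. By Proposition \ref{trapped}(iii), at every vertex reached without changing $a_4$ we have
\[
|a_1|,\ |a_2|,\ |a_3|>1/|m|>R .
\]
Now consider any move \eqref{move} in which the three unchanged entries have modulus greater than $R$. Let $\nu$ be the largest of these three moduli, and suppose that $|a_i|\le\nu$. Then
\[
|a_i'|\ge(R^2-3M-1)\nu=2\nu .
\]
So the three moves that follow it satisfy the same hypotheses. Every move that changes the entry $m$ satisfies them too. By induction, every one-sided curve other than the fourth one has trace of modulus greater than $R$.

It follows that an essential two-sided curve which does not lie in $S$ has trace of modulus at least $R^2-M>4$. Those that lie in $S$ are covered by Proposition \ref{trapped}. Hence $\U=\MCG(N)\cdot\V_N$ satisfies (I1) and the first part of (I2). Recurrence follows from that of $\phi$ on $\V$, since $\phi$ fixes $m$.

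Finally, the infimum of the moduli of the traces of one-sided curves is an invariant function, and it equals $|m|$ on $\V_N$. In each relative character variety that meets $\V_N$, the coordinate $m$ takes an open set of values. Disjoint intervals of values of $|m|$ give (I3).
\end{proof}

\subsection{Disjoint half-planes}

Let $\rho\colon\pi_1(S)\to\SL(2,\R)$ have its character in $\V$, with $d<-2$. Then $\rho(\beta)$ and $\rho(\delta)$ are hyperbolic, with translation lengths less than $0.7$. Let $\mathcal B$ be the set of boundary lines of the universal cover of $S$ that lie over $\beta$ or $\delta$. Each $l\in\mathcal B$ determines a geodesic $L(l)\subset\mathbb H^2$, the axis of the image of its stabilizer.

\begin{Lemma}\label{half}
There is a $\rho$-equivariant choice of closed half-planes $H(l)$ bounded by $L(l)$, for $l\in\mathcal B$, with the following property. If $l$ and $l'$ are joined by a lift of an essential simple arc of $S$, then $H(l)$ and $H(l')$ are at distance more than $\frac13$.
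\end{Lemma}

\begin{proof}
Let $\eta$ be $\beta$ or $\delta$, with trace $e$. An essential simple arc from $\eta$ to itself encircles one other boundary component. It is represented by a peripheral element $g$ such that $\eta g$ is an essential simple closed curve $\omega$. This gives a bijection between such arcs and the regions of $T$.

Conjugate so that $\rho(\eta)=\mathrm{diag}(\lambda,\lambda^{-1})$ has axis $L=(0,\infty)$, and write $\rho(g)=(g_{ij})$. Then $k=k_e(\omega)=g_{11}+g_{22}$ and $\psi(\omega)=\lambda g_{11}+\lambda^{-1}g_{22}$. Therefore
\[
Q_e(\omega)=(\psi(\omega)-\lambda k)(\psi(\omega)-\lambda^{-1}k)=-(e^2-4)\,g_{11}g_{22}.
\]
By Proposition \ref{trapped}(iv), $g_{11}g_{22}<0$, and hence also $g_{12}g_{21}<0$. So the points $\rho(g)^{\pm1}(0)$ and $\rho(g)^{\pm1}(\infty)$ all have the same sign. This means that exactly one of the two half-planes $H$ bounded by $L$ is disjoint from $\rho(g)H$. We call it the \emph{side} of the arc. The distance $D$ from $H$ to $\rho(g)H$ satisfies
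\[
\cosh D=|g_{11}g_{22}+g_{12}g_{21}|=1+\frac{2Q_e(\omega)}{e^2-4}>2.2,
\]
so $D>1.4$.

We claim that all these arcs have the same side. The three arcs at a vertex of $T$ can be made disjoint, and together with three subarcs of $\eta$ they bound a hexagon. Lifting the hexagon gives three translates $L_0,L_1,L_2$ of $L$. They are pairwise disjoint. Label the two sides of each translate equivariantly. By the previous paragraph, any two of the three lines face each other along sides with the same label.

Suppose that $L_0$ separates $L_1$ from $L_2$. Then the pairs $(L_0,L_1)$ and $(L_0,L_2)$ have opposite labels. But $L_1$ faces $L_2$ along the side on which it faces $L_0$, and $L_2$ faces $L_1$ along the side on which it faces $L_0$. This is a contradiction. So no line separates the other two, and the three arcs have the same side. The claim follows because $T$ is connected. This common side defines $H(l)$.

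It remains to consider a simple arc joining a line $l$ over $\delta$ to a line $l'$ over $\beta$. Let $g'$ generate the stabilizer of $l'$. Then $l$ and $g'l$ are joined by a lift of an essential simple arc. So $H(l)$ and $\rho(g')H(l)$ are at distance more than $1.4$. In particular the ideal boundary of $H(l)$ contains no endpoint of $L(l')$. By symmetry, that of $H(l')$ contains no endpoint of $L(l)$. Hence $H(l)$ and $H(l')$ are disjoint. If $D'$ is their distance, the triangle inequality gives $1.4<2D'+0.7$, so $D'>\frac13$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

For $\Sigma=S$, we project the island of Theorem \ref{A} to $\PSL(2,\R)$. For any other $\Sigma$ in the statement we can write
\[
\Sigma=S\cup\Sigma_\beta\cup\Sigma_\delta,
\]
where $\Sigma_\beta$ and $\Sigma_\delta$ are disjoint, connected, and attached along $\beta$ and $\delta$. Each of them is a M\"obius strip or has negative Euler characteristic, except that $\Sigma_\beta$ may be empty. Indeed, if $\Sigma$ has at least three boundary components, we take $\Sigma_\beta=\emptyset$. If it has two, its genus is at least two, and we divide the genus between the two pieces.

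Let $\V_\Sigma$ be the set of characters of representations $\rho$ with the following properties.
\begin{enumerate}[(a)]
\item The restriction of $\rho$ to $S$ has a lift to $\SL(2,\R)$ with character in $\V$ and $d<-2$. The length $\ell(\delta)$ is less than $\frac1{10}$.
\item If $\Sigma_\eta$ has negative Euler characteristic, then the restriction of $\rho$ to it is the holonomy of a hyperbolic structure with geodesic boundary, all of whose essential simple closed geodesics are longer than $\frac1{10}$. Its universal cover adjacent to a line $l$ over $\eta$ develops into $H(l)$.
\item If $\Sigma_\eta$ is a M\"obius strip, then $\rho$ sends its core to a glide reflection.
\end{enumerate}
These conditions are open. They can be satisfied, because $\V$ is a neighbourhood of a point with $d=-2$, and the boundary lengths of a hyperbolic surface can be prescribed. For the bound in (b), take pants curves of length $1$ and use the collar lemma. Each piece can be placed on the required side by reflecting it in $L(l)$ if necessary. When $\Sigma$ is orientable, $\rho$ takes values in $\PSL(2,\R)$. We set $\U=\MCG(\Sigma)\cdot\V_\Sigma$.

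\smallskip
\emph{Lengths.} Let $\rho\in\V_\Sigma$, and let $\omega$ be a simple closed curve which crosses $\beta\cup\delta$ essentially. Put it in minimal position and lift it to the universal cover of $\Sigma$. The lift crosses a sequence of lines $l_i$ over $\beta\cup\delta$. Let $H_i=H(l_i)$ if the lift leaves a copy of $S$ at $l_i$. If it enters a copy of $S$ there, let $H_i$ be the opposite closed half-plane.

Suppose that the lift runs through a copy of $S$ from $l_i$ to $l_{i+1}$. This segment projects to an essential simple arc. By Lemma \ref{half}, $H_{i+1}\subset H_i$, and the boundary lines of these half-planes are at distance more than $\frac13$. Suppose instead that it runs through an attached piece. Then $H_{i+1}\subset H_i$ by (b), or $H_{i+1}=H_i$ by (c), since a glide reflection exchanges the two sides of its axis.

So $\rho(\omega)$ maps a half-plane into itself and moves its boundary line a distance more than $\frac13$. Hence $\omega$ has length more than $\frac13$.

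The remaining essential curves lie in $S$ or in an attached piece, or are isotopic to $\beta$ or $\delta$. Those in $S$ are covered by Proposition \ref{trapped}, and those in a piece of negative Euler characteristic by (b). Since $b>2.04$, the curve $\beta$ has length more than $\frac15$, so the core of a M\"obius strip $\Sigma_\beta$ has length more than $\frac1{10}$. This proves (I1) and the first part of (I2).

\smallskip
\emph{Invariant open sets.} The same estimates show that, on $\V_\Sigma$, the infimum of the lengths of all essential simple closed curves is $\ell(\delta)/2$ if $\Sigma_\delta$ is a M\"obius strip, and $\ell(\delta)$ otherwise. This infimum is $\MCG(\Sigma)$-invariant. The curve $\delta$ is not a boundary component of $\Sigma$, and its length can be varied in $\V_\Sigma$ while the boundary traces stay fixed. Disjoint intervals of values of $\ell(\delta)$ give (I3).

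\smallskip
\emph{Recurrence.} Fix the four boundary traces of $S$ and the structures on the attached pieces. The corresponding subset of $\V_\Sigma$ fibres over the intersection of $\V$ with a relative character variety of $S$. The fibres are the orbits of the twist flows along those curves $\eta\in\{\beta,\delta\}$ for which $\chi(\Sigma_\eta)<0$. After dividing by the Dehn twists about these curves, the fibres become compact tori, possibly points.

Extend $\phi$ by the identity outside $S$. It commutes with the twist flows. So it preserves the finite measure given by the area on the base and the Haar measure on the fibres. Poincar\'e's recurrence theorem and Fubini's theorem show that almost every point of $\V_\Sigma$ is recurrent. This completes the proof of (I2) and of Theorem \ref{B}. \qed

\section{Concluding Remarks}\label{s:remarks}

\subsection{The remaining surfaces}

Theorem \ref{B} does not cover the two-holed torus or the surfaces with one boundary component. Our construction leaves two boundary components of $S$ free, and we do not know whether islands exist in those cases. We also do not classify the dynamics outside the islands.

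\subsection{Other H\'enon maps}

The constant $-\frac{10}3$ in \eqref{tangent} can be replaced by any real number $g$, by taking $\kappa=\mu(1+4\mu)/(4+2g\e^2)$. Proposition \ref{trapped} is unchanged, and the limit \eqref{henon} becomes
\[
u_{n+1}+u_{n-1}=-(0.9\,g+2)\,u_n+u_n^2 .
\]
So every area-preserving H\'enon map with a real fixed point arises as a limit. This suggests that a complete description of the real dynamics is at least as hard as that of the conservative H\'enon family.

\subsection{Complex characters and closed surfaces}

The islands are open only among real characters. Our results do not decide whether the action on the complement of the Bowditch set is ergodic for $\SL(2,\mathbb C)$. They do not bear on Goldman's conjectures for closed surfaces either. They do show that no proof of a dichotomy for real characters can apply equally to closed surfaces and to all surfaces with boundary.

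\appendix

\section{The Birkhoff invariant of the H\'enon map}\label{app}

The following computation is classical; compare \cite{DMS}.

\begin{Lemma}\label{birkhoff}
The origin is a twist point of the map $(u_{n-1},u_n)\mapsto(u_n,u_{n+1})$ defined by \eqref{henon}.
\end{Lemma}

\begin{proof}
The eigenvalues are $e^{\pm i\pi/3}$, so there is no resonance of order at most $4$. The Birkhoff normal form provides a frequency $\varpi=\frac\pi3+\tau_1h^2$ and a function
\[
u(h,\vartheta)=h\cos\vartheta+h^2u^{(2)}(\vartheta)+h^3u^{(3)}(\vartheta)
\]
such that
\[
u(h,\vartheta+\varpi)+u(h,\vartheta-\varpi)=u(h,\vartheta)+u(h,\vartheta)^2+O(h^4).
\]
Here $u^{(2)}$ contains only the harmonics $0$ and $2$, and $\tau_1$ is a non-zero multiple of the first Birkhoff invariant.

The terms in $h^2$ give $u^{(2)}=\frac12-\frac14\cos2\vartheta$. Now compare the coefficients of $h^3\cos\vartheta$. The function $u^{(3)}$ contributes equally to both sides, and what remains is
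\[
-2\tau_1\sin\frac\pi3=2\cdot\frac12-\frac14=\frac34 .
\]
Hence $\tau_1\ne0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bow} B. H. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998), 697--736.

\bibitem{Br} R. J. Brown, \emph{Anosov mapping class actions on the $SU(2)$-representation variety of a punctured torus}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{CMS} D. Chasteen-Boyd, S. Maloni and S. Schlich, \emph{Dynamics and geometry of character varieties for surface groups}, arXiv:2607.06473.

\bibitem{DMS} H. R. Dullin, J. D. Meiss and D. Sterling, \emph{Generic twistless bifurcations}, Nonlinearity 13 (2000).

\bibitem{FGLM} G. Forni, W. Goldman, S. Lawton and C. Matheus, \emph{Non-ergodicity on $SU(2)$ and $SU(3)$ character varieties of the once-punctured torus}, Ann. H. Lebesgue 7 (2024).

\bibitem{Gol} W. M. Goldman, \emph{The modular group action on real $SL(2)$-characters of a one-holed torus}, Geom. Topol. 7 (2003), 443--486.

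\bibitem{GMST} W. Goldman, G. McShane, G. Stantchev and S. P. Tan, \emph{Automorphisms of two-generator free groups and spaces of isometric actions on the hyperbolic plane}, Mem. Amer. Math. Soc. 259 (2019).

\bibitem{JR} V. Joshi and I. Ryu, \emph{From Bowditch question to Goldman conjecture for type-preserving representations}, arXiv:2609.02065.

\bibitem{Lin} Y. Lin, \emph{Goldman's ergodicity conjecture and branched developing maps}, arXiv:2611.20374.

\bibitem{MP} S. Maloni and F. Palesi, \emph{On the character variety of the three-holed projective plane}, arXiv:1509.08341.

\bibitem{MPT} S. Maloni, F. Palesi and S. P. Tan, \emph{On the character variety of the four-holed sphere}, Groups Geom. Dyn. 9 (2015).

\bibitem{MW} J. March\'e and M. Wolff, \emph{The modular action on $\PSL_2(\R)$-characters in genus $2$}, Duke Math. J. 165 (2016).

\bibitem{MS} J. W. Morgan and P. B. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984).

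\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

\bibitem{SM} C. L. Siegel and J. K. Moser, \emph{Lectures on celestial mechanics}, Springer, 1971.

\bibitem{TWZ} S. P. Tan, Y. L. Wong and Y. Zhang, \emph{Generalized Markoff maps and McShane's identity}, Adv. Math. 217 (2008).

\bibitem{Wan} X. Wan, \emph{Ergodicity of the mapping class group action on components with small nonzero Euler number}, arXiv:2611.34353.

\bibitem{Yang} T. Yang, \emph{On type-preserving representations of the four-punctured sphere group}, Geom. Topol. 20 (2016).

\end{thebibliography}

\end{document}
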